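\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\def\oM{\overline{\mathcal{M}}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\oK{\overline{K}}
\def\pt{\mathsf{p}}
\def\Sym{\mathsf{Sym}}
\def\GL{{\rm GL}}
\def\Tr{{\rm Tr}}
\def\ev{{\rm ev}}
\def\pr{{\rm pr}}
\def\qed{{\hfill $\Diamond$}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
{\theorembodyfont{\rmfamily}
\newtheorem{example}[proposition]{Example}
}

\title{Semisimple quantum cohomology\\ and the standard conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip=16pt
\maketitle

\begin{abstract}
We prove Grothendieck's standard conjectures for all powers of a nonsingular projective complex variety with semisimple small quantum cohomology. More generally, semisimplicity along the algebraic classes suffices. The algebraic classes on the powers are then the invariants of a finite group which permutes the idempotents of the quantum product. Dubrovin's conjecture predicts that this group is trivial. We prove triviality in dimension at most~5 and for Fano varieties of large index, but not in general.
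\end{abstract}

\section{Introduction}

\subsection{Semisimple quantum cohomology}
Let $X$ be a nonsingular, connected, projective complex variety of dimension $n>0$. The genus~$0$ Gromov-Witten invariants deform the cup product on
$$H=H^\star(X,\Q).$$
Dubrovin's conjecture~\cite{D}, in the form extended beyond Fano varieties~\cite{Ba}, asserts that the deformed product is generically semisimple exactly when $X$ carries a full exceptional collection. Such a collection forces the rational Chow motive of $X$ to be a sum of Lefschetz motives~\cite{MT}. Semisimplicity, a condition on curve counts, should therefore control all algebraic cycles on $X$. In particular, it should imply the standard conjectures and the Hodge conjecture for every power $X^k$.

The basic result in this direction is due to Hertling, Manin, and Teleman~\cite{HMT}: semisimplicity implies that all cohomology is of Hodge type $(p,p)$. Their argument produces no algebraic cycles. More recently, the action of Hodge-theoretic and motivic symmetry groups on quantum cohomology was used in~\cite{KKPY} to construct birational invariants. We study here the algebraic classes themselves. The argument is short and has three ingredients.
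\begin{itemize}
\item[(i)] The quantum product at an algebraic class is given by an algebraic correspondence~\cite{Be,BM}.
\item[(ii)] In the semisimple case, the quantum Euler class of~\cite{Ab} is invertible, and converts integration over $X$ into summation over the idempotents.
\item[(iii)] A system of algebras of functions on the powers of a finite set, closed under the natural operations, consists of the invariants of a permutation group. This is Krasner's Galois correspondence~\cite{Kr}.
\end{itemize}

\subsection{The main result}
For a nonsingular projective variety $Y$, let
$$A(Y)\subset H^\star(Y,\Q)$$
be the span of the classes of subvarieties. Given a graded subspace $V$ of the even cohomology of $X$, we say that $X$ is {\it semisimple along} $V$ if the even quantum cohomology is semisimple at the generic point of $V$. The precise definition, which requires no convergence, is given in Section~\ref{defs}. Each of the following conditions implies the next:
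\begin{itemize}
\item[--] semisimplicity of the small quantum cohomology, which is the case $V=0$;
\item[--] semisimplicity along $A(X)$;
\item[--] {\it generic semisimplicity}, where $V$ is the entire even cohomology.
\end{itemize}
By~\cite{HMT}, the last two conditions coincide if the Hodge conjecture holds for $X$.

Two algebraic subgroups of $\GL(H)$, defined over $\Q$, enter the statement.
\begin{itemize}
\item[(i)] {\bf The cycle group} $G(X)$ consists of the maps which fix every class in $A(X^k)\subset H^{\otimes k}$, for all $k$.
\item[(ii)] {\bf The symmetry group} $\Sym(X)$ consists of the degree preserving maps $g$ which fix $1$ and $c_1(X)$ and satisfy
$$\langle gx_1,\dots,gx_m\rangle_\beta=\langle x_1,\dots,x_m\rangle_\beta$$
for all genus~$0$ invariants with $m\geq 3$ insertions.
\end{itemize}

\begin{theorem}\label{main}
Assume that $X$ is semisimple along $A(X)$. Then, for every $k\geq 1$:
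\begin{itemize}
\item[{\rm (i)}] Homological and numerical equivalence agree on $X^k$, and $X^k$ satisfies the standard conjectures of Lefschetz and K\"unneth type.
\item[{\rm (ii)}] The group $G(X)$ is finite, and
$$A(X^k)=H^\star(X^k,\Q)^{G(X)}.$$
\item[{\rm (iii)}] We have $G(X)\subset \Sym(X)$. Hence every class on $X^k$ fixed by $\Sym(X)$ is algebraic.
\end{itemize}
\end{theorem}

Thus the Hodge conjecture holds for the powers of $X$ up to a finite group. It holds in full when the genus~$0$ theory has no symmetries. Under the weaker hypothesis of generic semisimplicity, we obtain the following statement.

\begin{theorem}\label{generic}
Assume that $X$ is generically semisimple. Then $X$ is rationally connected, and:
\begin{itemize}
\item[{\rm (i)}] $H^{2p}(X,\Q)$ is spanned by algebraic classes for $p\leq 2$ and for $p\geq n-2$. In particular, all cohomology is algebraic if $n\leq 5$.
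\item[{\rm (ii)}] If $n\leq 3$, the rational Chow motive of $X$ is a sum of Lefschetz motives.
\item[{\rm (iii)}] The conclusions of Theorem~\ref{main} hold whenever $X$ satisfies the standard conjecture of Lefschetz type. This is the case if $n\leq 6$.
\end{itemize}
\end{theorem}

These results fall short of the full prediction of Dubrovin's conjecture in three respects. We do not prove that $G(X)$ is always trivial. For $n\geq 7$, we do not derive the standard conjectures from generic semisimplicity alone. For $n\geq 4$, we do not pass from homological to rational equivalence.

\begin{example}
Let $X$ be a quadric of even dimension $n\geq 6$. The small quantum cohomology is semisimple, with $n+2$ idempotents. A reflection of the quadric defines an element of $\Sym(X)$ which acts by $-1$ on the primitive class in $H^n$. Every class obtained by contracting Gromov-Witten classes with each other and with the hyperplane class is fixed by the reflection. The primitive class is algebraic, since it is a difference of two linear subspaces, but it cannot be produced in this way. Additional geometric input is therefore needed to remove the finite group from Theorem~\ref{main}.
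\end{example}

For Fano varieties of large index, the triviality of $G(X)$ is proved in Proposition~\ref{fano}.

\section{Quantum products}

\subsection{Definitions}\label{defs}
Let $\Lambda$ be the ring of formal sums $\sum_\beta a_\beta Q^\beta$, where $a_\beta\in\Q$ and $\beta$ runs over the effective curve classes in $H_2(X,\Z)$ modulo torsion. Comparing terms of lowest degree with respect to an ample class shows that $\Lambda$ is a domain.

Let $V$ be a graded subspace of the even cohomology, with homogeneous basis $\{T_a\}$. We set
$$\tau=\sum_a t_aT_a,\qquad K_V={\rm Frac}\,\Lambda[[t]].$$
Writing $(\,,\,)$ for the Poincar\'e pairing, the quantum product on $H\otimes K_V$ is defined by
\begin{equation}\label{product}
(x\bullet y,z)=\sum_{\beta}\sum_{m\geq 0}\frac{Q^\beta}{m!}\,\langle x,y,z,\underbrace{\tau,\dots,\tau}_{m}\rangle_\beta .
\end{equation}
It is associative and supercommutative, with unit $1$; see~\cite{Be,BM}.

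We say that $X$ is {\it semisimple along} $V$ if the even part of $H\otimes K_V$ is a semisimple algebra. Equivalently, the discriminant of its trace form is a nonzero element of $\Lambda[[t]]$. If $V\subset V'$, the discriminant for $V$ is obtained from that for $V'$ by setting some variables to zero. Hence semisimplicity along $V$ implies semisimplicity along $V'$.

\subsection{Symmetries}
The next lemma is essentially contained in~\cite{HMT}. We include a proof, since the statement about $\Sym(X)$ is needed over the Novikov ring.

\begin{lemma}\label{sym}
If $X$ is generically semisimple, then $X$ has no odd cohomology, $\Sym(X)$ is finite, and all cohomology is of type $(p,p)$.
\end{lemma}

\noindent{\bf Proof.}
Suppose $x,y$ are odd classes with $(x,y)\neq 0$. The even element $x\bullet y$ is nonzero, since it pairs nontrivially with $1$. Its square vanishes by supercommutativity. This contradicts semisimplicity, so $H$ is even.

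We now take $V=H$. Let $T_a\in H^{2d_a}$, and define
$$E=c_1(X)+\sum_a(1-d_a)\,t_aT_a,\qquad U=E\,\bullet\,,\qquad \mu(T_a)=\Big(d_a-\frac n2\Big)T_a.$$
View $E$ also as a vector field, identifying $T_a$ with $\partial_a=\partial/\partial t_a$. By the dimension constraint and the divisor equation, the series $F_{abc}=(T_a\bullet T_b,T_c)$ satisfy
$$E(F_{abc})=(d_a+d_b+d_c-n)\,F_{abc}.$$
It follows that $\partial_a(UT_b,T_c)=(1+d_b+d_c-n)F_{abc}$, or equivalently
\begin{equation}\label{du}
\partial_aU=T_a\bullet\,+\,[\,T_a\,\bullet\,,\mu\,].
\end{equation}

The derivations $\partial_a$ extend uniquely to an algebraic closure of $K_H$. Over the closure, let $\varepsilon_i$ be the primitive idempotents, let $P_i$ be multiplication by $\varepsilon_i$, and let $u_i=\Tr(UP_i)$ be the eigenvalues of $U$. Since $P_i$ is a projector commuting with $U$, we have $\Tr(U\,\partial_aP_i)=0$. Since $P_i$ also commutes with $T_a\,\bullet$, equation~\eqref{du} gives
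\begin{equation}\label{canonical}
T_a\bullet\varepsilon_i=(\partial_au_i)\,\varepsilon_i .
\end{equation}

For $g\in\Sym(X)$, we have $U(g\tau)=g\,U(\tau)\,g^{-1}$. Thus, if $\xi$ lies in the Lie algebra of $\Sym(X)$, the linear vector field $\xi\tau$ annihilates the characteristic polynomial of $U$, and hence each $u_i$. By~\eqref{canonical}, $(\xi\tau)\bullet\varepsilon_i=0$ for all $i$. Summing over $i$ gives $\xi\tau=0$, so $\xi=0$. Therefore $\Sym(X)$ is finite.

Finally, let $s\in\C^\star$ act on $H^{p,q}$ by $s^{p-q}$. Since the virtual classes are algebraic, this defines a homomorphism from $\C^\star$ to $\Sym(X)(\C)$. The homomorphism must be trivial, so $H^{p,q}=0$ for $p\neq q$. \qed

\subsection{The standard conjectures}\label{std}
Let $Y$ be a nonsingular projective complex variety of dimension $d$, with ample class $h$. The standard conjecture of Lefschetz type asserts that, for each $j<d$, the inverse of
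$$h^{d-j}:H^j(Y,\Q)\to H^{2d-j}(Y,\Q)$$
is induced by an algebraic correspondence. The conjecture of K\"unneth type asserts that the K\"unneth components of the diagonal are algebraic. We use the following classical facts; see~\cite{K1,K2}.
\begin{itemize}
\item[(a)] If homological and numerical equivalence agree on $Y\times Y$, then $Y$ satisfies the conjecture of Lefschetz type.
\item[(b)] The conjecture of Lefschetz type is stable under products. It implies the conjecture of K\"unneth type and the agreement of homological and numerical equivalence.
\end{itemize}

\section{Proof of Theorem~\ref{main}}

\subsection{Algebraic classes as functions}
Assume that $X$ is semisimple along $A(X)$. By Lemma~\ref{sym}, there is no odd cohomology. Let $\oK$ be an algebraic closure of $K_{A(X)}$, and let
$$\{\varepsilon_i\}_{i\in I},\qquad |I|=N=\dim H,$$
be the primitive idempotents of $H\otimes\oK$. We give
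$$H^\star(X^k,\Q)\otimes\oK=(H\otimes\oK)^{\otimes k}$$
the tensor product algebra structure, again denoted by $\bullet$. The idempotent basis identifies it with the algebra of all functions $I^k\to\oK$ under pointwise multiplication. We study the subspaces
$$C_k=A(X^k)\otimes\oK .$$

The idempotents are orthogonal for the Poincar\'e pairing, so the scalars
$$w_i=(\varepsilon_i,\varepsilon_i)=\int_X\varepsilon_i$$
are nonzero. The class of the diagonal, and its image under the quantum product, are
$$\Delta=\sum_i w_i^{-1}\,\varepsilon_i\otimes\varepsilon_i,\qquad e=\sum_i w_i^{-1}\,\varepsilon_i .$$
The element $e$ is the quantum Euler class of~\cite{Ab}. It is invertible, and for every function $f$ on $I$ we have
\begin{equation}\label{sum}
\int_X e\bullet f=\sum_{i\in I}f(i).
\end{equation}

\begin{lemma}\label{closed}
The spaces $C_k$ have the following properties.
\begin{itemize}
\item[{\rm (i)}] Each $C_k$ is a subalgebra containing the constants, and $e\in C_1$.
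\item[{\rm (ii)}] The system $(C_k)$ is stable under permuting variables and under adding a variable on which the function does not depend.
\item[{\rm (iii)}] Summation over the last variable maps $C_{k+1}$ to $C_k$.
\item[{\rm (iv)}] The Kronecker function $\delta(i,j)$ lies in $C_2$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof.}
The trilinear form~\eqref{product} is dual to a class $\Gamma$ on $X^3$ with coefficients in $\Lambda[[t]]$. The coefficient of each monomial in $\Gamma$ is a rational multiple of a class
$$(\ev_1,\ev_2,\ev_3)_\star\Big([\oM_{0,m+3}(X,\beta)]^{\rm vir}\cap\prod_{s=1}^m\ev_{s+3}^\star T_{a_s}\Big).$$
The virtual class is algebraic~\cite{Be}, and so are the classes $T_a\in A(X)$. Since $A(X^3)$ is finite dimensional, we conclude that $\Gamma\in C_3$.

Regard $\Gamma^{\otimes k}$ as a class on $X^k\times X^k\times X^k$. Then
$$f\bullet f'=(\pr_3)_\star\big(\Gamma^{\otimes k}\cup\pr_1^\star f\cup\pr_2^\star f'\big),$$
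so $C_k$ is closed under multiplication. The constant function $1$ is the fundamental class. Similarly,
$$e=(\pr_3)_\star(\Gamma\cup\pr_{12}^\star\Delta)\in C_1 .$$
This proves (i). The operations in (ii) are pullbacks. By~\eqref{sum}, the operation in (iii) is multiplication by $1\otimes\cdots\otimes1\otimes e$, followed by pushforward along the last factor. For (iv), the inverse of $e$ is a polynomial in $e$, so it lies in $C_1$, and
$$\delta=\Delta\bullet(e^{-1}\otimes 1).$$
\qed

\vskip.1in
A unital subalgebra of the functions on a finite set consists of all functions which are constant on the parts of a partition. Thus $C_k$ determines a partition of $I^k$, whose parts we call {\it blocks}. The characteristic functions ${\bf 1}_O$ of the blocks form a basis of $C_k$.

\subsection{Numerical equivalence}
Let $f\in C_k$ be nonzero, and choose a block $O$ on which $f$ takes a value $c\neq 0$. Applying~\eqref{sum} in each variable, we find
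$$\big(f,\ {\bf 1}_O\bullet e^{\otimes k}\big)=\sum_{{\bf i}\in O}f({\bf i})=c\cdot|O|\neq 0 .$$
The class ${\bf 1}_O\bullet e^{\otimes k}$ lies in $C_k$. Hence the Poincar\'e pairing is nondegenerate on $A(X^k)\otimes\oK$, and therefore on $A(X^k)$.

In other words, homological and numerical equivalence agree on $X^k$ for every $k$. Facts (a) and (b) of Section~\ref{std}, applied to $Y=X^k$, complete the proof of part~(i).

\subsection{The finite group}
Let $G_0$ be the group of permutations of $I$ which fix every function in every $C_k$. The following is the form of Krasner's correspondence~\cite{Kr} that we need.

\begin{lemma}\label{krasner}
The algebra $C_k$ consists of all $G_0$-invariant functions on $I^k$.
\end{lemma}

\noindent{\bf Proof.}
Choose an enumeration ${\bf i}=(i_1,\dots,i_N)$ of $I$, and let $O\subset I^N$ be the block containing it. We first show that
\begin{equation}\label{orbit}
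O=G_0\cdot{\bf i}.
\end{equation}
The orbit is contained in $O$, since $G_0$ fixes ${\bf 1}_O$. Conversely, let ${\bf j}\in O$. The Kronecker function of any two variables is constant on $O$, so the entries of ${\bf j}$ are distinct. Hence ${\bf j}=g\,{\bf i}$ for a permutation $g$ of $I$.

For $f\in C_k$ and a map $\sigma:\{1,\dots,k\}\to\{1,\dots,N\}$, consider
$$f_\sigma(x_1,\dots,x_N)=f(x_{\sigma(1)},\dots,x_{\sigma(k)})
=\sum_{{\bf y}\in I^k}f({\bf y})\prod_{s=1}^k\delta(y_s,x_{\sigma(s)}).$$
By Lemma~\ref{closed}, $f_\sigma\in C_N$, so $f_\sigma({\bf j})=f_\sigma({\bf i})$. Every point of $I^k$ has the form $(i_{\sigma(1)},\dots,i_{\sigma(k)})$ for some $\sigma$. Thus $g$ fixes $f$. We conclude that $g\in G_0$, which proves~\eqref{orbit}.

Next, by Lemma~\ref{closed}, the function
$${\bf y}\ \mapsto\ \sum_{{\bf x}\in I^N}{\bf 1}_O({\bf x})\prod_{s=1}^k\delta(y_s,x_{\sigma(s)})$$
lies in $C_k$. By~\eqref{orbit}, it is a positive integer multiple of the characteristic function of the $G_0$-orbit of $(i_{\sigma(1)},\dots,i_{\sigma(k)})$. As $\sigma$ varies, these functions span the invariants. \qed

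\vskip.1in
An element of $G(X)(\oK)$ fixes $\Delta$ and $\Gamma$. It therefore preserves the pairing and the quantum product, and permutes the idempotents. Conversely, each element of $G_0$ defines a linear map fixing all algebraic classes. Hence
$$G(X)(\oK)=G_0 ,$$
and $G(X)$ is finite. By Lemma~\ref{krasner}, the inclusion
$$A(X^k)\subset H^\star(X^k,\Q)^{G(X)}$$
becomes an equality after extension of scalars to $\oK$. This proves part (ii).

By part (i), the K\"unneth projectors are algebraic, so $G(X)$ preserves degrees. It fixes $1$, $c_1(X)$, and the pairing. It also fixes the algebraic classes
$$(\ev_1,\dots,\ev_m)_\star[\oM_{0,m}(X,\beta)]^{\rm vir}\in A(X^m),$$
and so preserves the Gromov-Witten invariants with arbitrary insertions. Thus $G(X)\subset\Sym(X)$, which proves part (iii). \qed

\section{Generic semisimplicity}

We now prove Theorem~\ref{generic}. The first step rests on the familiar fact that a nonzero genus~$0$ invariant with two point insertions forces rational connectedness; see~\cite{V,T}, and~\cite{Ta} for a recent application to toric varieties. The deduction is elementary and may be known to experts.

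\begin{proposition}\label{rc}
A generically semisimple variety $X$ is rationally connected.
\end{proposition}

\paragraph{Proof.}
Suppose not. Since $X$ is nonsingular, it is then not rationally chain connected~\cite{KMM}. Consequently, none of the maps
$$(\ev_1,\ev_2):\oM_{0,m}(X,\beta)\to X\times X$$
is surjective. All invariants with two insertions of the point class $\pt$ therefore vanish. By~\eqref{product}, $\pt\bullet\pt=0$, which contradicts semisimplicity. \qed

\paragraph{Proof of Theorem~\ref{generic}.}
By Lemma~\ref{sym}, every rational class on $X$ is a Hodge class. By Proposition~\ref{rc}, ${\rm CH}_0(X)=\Z$.

Bloch and Srinivas~\cite{BS} prove the Hodge conjecture in codimension~$2$ for varieties whose group of zero-cycles is supported in dimension at most~$3$. Together with the Lefschetz $(1,1)$ theorem, this shows that $H^2$ and $H^4$ are algebraic. The hard Lefschetz theorem then gives the same for $H^{2n-2}$ and $H^{2n-4}$. This proves (i).

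Let $n\leq 3$. Homologically trivial divisors and zero-cycles vanish with $\Q$-coefficients. Since ${\rm CH}_0(X)=\Z$, homologically trivial cycles of codimension~$2$ inject rationally into the intermediate Jacobian~\cite{BS}, which is zero because $H^3=0$. Hence ${\rm CH}^\star(X)_\Q$ is finite dimensional. A complex variety with finite dimensional rational Chow groups has Chow motive equal to a sum of Lefschetz motives~\cite{Ki}. This proves (ii).

For (iii), assume that $X$ satisfies the conjecture of Lefschetz type. Part (i) of Theorem~\ref{main} follows from fact (b) of Section~\ref{std}. The last paragraph of the proof of Theorem~\ref{main} then shows that $G(X)\subset\Sym(X)$, so $G(X)$ is finite by Lemma~\ref{sym}.

Under the same assumption, the homological motives generated by $X$ form a semisimple Tannakian category~\cite{J,An}. The algebraic classes on the powers of $X$ are exactly the invariants of the kernel of the Tate character of its Tannakian group. This kernel is contained in $G(X)$, so every $G(X)$-invariant class is algebraic.

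Finally, let $n\leq 6$. By (i), $H^j$ is algebraic for all $j<n$. The inverse of the Lefschetz map on $H^j$ is an element of $H^j\otimes H^j$, and is therefore algebraic. \qed

\section{Fano varieties of large index}

The index of a Fano variety $X$ is the largest integer $r$ dividing $c_1(X)$. The small quantum product is graded modulo $r$. When $r$ is large, the grading leaves no room for transcendental classes.

\begin{proposition}\label{fano}
Let $X$ be a Fano variety of dimension $n$ and index $r\geq n-4$, with semisimple small quantum cohomology. If
$$(n,r)\notin\{(6,2),\ (6,3),\ (8,4)\},$$
then all cohomology of $X$ is algebraic, and $G(X)$ is trivial.
\end{proposition}

\paragraph{Proof.}
By Theorem~\ref{generic}, we may assume $n\geq 6$. Let $W\subset H$ be the orthogonal complement of $A(X)$, and suppose $W\neq 0$. By Theorem~\ref{main}(i), the pairing is nondegenerate on $W$. By Theorem~\ref{generic}(i),
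$$W\subset\bigoplus_{p=3}^{n-3}H^{2p}(X,\Q).$$
Let $K$ be the fraction field of $\Lambda$. As in Lemma~\ref{closed}, $A(X)\otimes K$ is a subalgebra for the small quantum product. Its orthogonal complement $W\otimes K$ is a module over it.

Assign to $H^{2p}\otimes K$ the degree $p$ modulo $r$. The space $W$ occupies at most $n-5<r$ of the residues. Quantum multiplication by an ample class $h$ raises the degree by $1$, so it is nilpotent on $W\otimes K$. By semisimplicity it is also diagonalizable, and hence zero. Taking the coefficient of $Q^0$, we find
$$h\cup W=0 .$$
By the hard Lefschetz theorem, $W$ has no component below the middle degree. By nondegeneracy of the pairing, $W\subset H^n$. In particular, $n$ is even.

The quantum Euler class is algebraic, invertible, and of degree $n$ modulo $r$. It acts invertibly on $W\otimes K$, which lies in a single degree. Hence $r$ divides $n$. If $r=n$, then $X$ is a quadric~\cite{KO} and $W=0$. Otherwise
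$$n-4\leq r\leq \frac n2,$$
which leaves only the three excluded pairs. \qed

\end{document}
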